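\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\dv}{div}
\newcommand{\Hom}{\mathcal{H}om}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title[The Number of Families of Space Curves]{Sharp Large-Degree Growth for the Number of Families of Space Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hilbert scheme of smooth connected curves of degree $d$ in $\PP^3$ has $\exp(\Theta(d^{3/2}))$ irreducible components, and that the same holds for the Chow variety. The upper bound, which has no logarithmic loss, rests on a count of equisingular families of hypersurfaces by the multiplicity of the discriminant. Curves of large genus are reduced to curves of small genus by imposing multiple points. The lower bound comes from linking smooth curves to nonsmoothable nodal curves with arbitrary incidence graphs.
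\end{abstract}

\maketitle

\section*{Introduction}

The classification of algebraic space curves began with the memoirs of Halphen \cite{Hal} and Noether \cite{Noe}, who tabulated the families of low degree. Today a family means an irreducible component of a Hilbert scheme or a Chow variety. Gruson--Peskine \cite{GP} decided which degrees and genera occur, Eisenbud--Harris \cite{EH} found the largest dimension of a family of given degree, and Mumford \cite{Mum} showed that a component can be everywhere nonreduced. No classification is in sight in large degree. One can still ask how long such a classification would have to be.

We work over $\CC$. Let $\mathcal H_{d,g}$ be the Hilbert scheme of smooth connected curves of degree $d$ and genus $g$ in $\PP^3$, and let $\mathcal C_d$ be the Chow variety of effective $1$-cycles of degree $d$ in $\PP^3$. Put
\[
 N_d:=\sum_g\#\{\text{irreducible components of }\mathcal H_{d,g}\},
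 \qquad
 \overline N_d:=\#\{\text{irreducible components of }\mathcal C_d\}.
\]
By Hironaka's lemma \cite[III.9.12]{Har77}, a one-parameter family of cycles specializing to a smooth connected curve is a flat family of smooth curves. Hence distinct components of the $\mathcal H_{d,g}$ are dense in distinct components of $\mathcal C_d$, and $N_d\le\overline N_d$.

Arithmetically Cohen--Macaulay curves form one component for each Hilbert function \cite{Ell}, which accounts for only $\exp(O(\sqrt d))$ components. Ellia, Hirschowitz and Mezzetti \cite{EHM} proved that no polynomial in $d$ and $g$ bounds the number of components of $\mathcal H_{d,g}$. In the other direction, Catanese \cite{Cat} and Koll\'ar \cite[Exercise~I.3.28]{Kol} derived upper bounds from the equations of the Chow variety; see also \cite{CGM}. For curves, Koll\'ar's bound has the form $\exp(O(d^2\log d))$. We have not found sharper estimates in the literature. Here we determine the order of magnitude of $\log N_d$ and $\log\overline N_d$.

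\subsection{Main theorem}

\begin{theorem}\label{thm:main}
There are constants $c_1,c_2>0$ such that, for all large $d$,
\[
 \exp(c_1d^{3/2})\le N_d\le\overline N_d\le\exp(c_2d^{3/2}).
\]
One may take any $c_1<(\log 2)/729$.
\end{theorem}

An integral curve of degree $d$ lies on a surface of degree less than $\sqrt{6d}$, and such a surface has $O(d^{3/2})$ coefficients. This explains the exponent. However, B\'ezout's theorem for equations of degree $d^{O(1)}$ loses a factor $\log d$ for each unknown. Most of the work goes into avoiding that loss.

The argument has four parts. We first show that a jump of $j$ in the multiplicity of the discriminant occurs in codimension $O(j)$. The method of Demailly's self-intersection inequality \cite{Dem} then counts equisingular families with no logarithm. Next, we describe a curve of small genus by few coefficients, using auxiliary functions on it. For a curve of large genus, we find in its linear system a pencil of curves of small genus that still identifies its component. Finally, we encode arbitrary bipartite graphs in smooth curves by liaison.

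\subsection{Plan of the paper}

Section~\ref{sec:strata} counts equisingular families. Sections~\ref{sec:small} and~\ref{sec:large} prove the upper bound in small and large genus. Section~\ref{sec:lower} proves the lower bound and completes the proof.

\section{Discriminants and equisingular families}\label{sec:strata}

The degree of a reducible variety is the sum of the degrees of its components. An \emph{arc} is a map from a germ of a smooth algebraic curve, viewed as a small disc with coordinate $t$. If $\varphi$ is a constructible function on an irreducible variety $W$, then $\varphi(W)$ denotes its generic value.

\subsection{Polar degrees}

Let $V_e$ be the space of forms of degree $e\ge2$ on $\PP^n$. For $P\in V_e\setminus0$, let $\cG(P)\subset\PP^n\times\check\PP^n$ be the closure of the graph of $\nabla P$. With $h,\check h$ the hyperplane classes, the \emph{polar degrees} of $P$ are $\delta_i(P)=\int_{\cG(P)}h^{n-i}\check h^i$. By \cite{DP} and \cite{Huh12}, a general $k$-plane $\Lambda_k$ satisfies
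\begin{equation}\label{eq:euler}
 \chi(\Lambda_k\setminus\{P=0\})=\sum_{i=0}^k(-1)^i\delta_i(P),
\end{equation}
whether or not $P$ is reduced. Along an arc $P_t$ in $V_e\setminus0$,
\begin{equation}\label{eq:limit}
 \lim_{t\to0}\cG(P_t)=\cG(P_0)+\mathcal B,
\end{equation}
where $\mathcal B$ is an effective $n$-cycle lying over $\{\nabla P_0=0\}$. Thus $\delta_i(P_t)\ge\delta_i(P_0)$, with equality for all $i$ exactly when $\mathcal B=0$.

Let $\nu(P)$ be the multiplicity of the discriminant at $P$. The following is a form of the formula of Aluffi--Cukierman \cite{AC}.

\begin{lemma}\label{lem:mult}
We have $\nu(P)=(n+1)(e-1)^n-\sum_{i=0}^n(e-1)^{n-i}\delta_i(P)$.
\end{lemma}

\begin{proof}
For general $T$, the polynomial $\Disc(P+\tau T)$ has degree $(n+1)(e-1)^n$ and order $\nu(P)$ at $\tau=0$. Its other roots are simple and give general singular forms, each with one singular point. They therefore correspond to the points where $\nabla P$ is nonzero and proportional to $\nabla T$. Let $\mathcal Q$ be the universal quotient bundle on $\check\PP^n$. As $T$ varies, the sections $\nabla T$ generate $\OO(e-1)\boxtimes\mathcal Q$. By Bertini's theorem the number of these points is $\int_{\cG(P)}c_n(\OO(e-1)\boxtimes\mathcal Q)=\sum_i(e-1)^{n-i}\delta_i(P)$.
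\end{proof}

\subsection{Zeros of logarithmic forms}

An \emph{arrangement} $\cA$ will mean a union of $\binom{n+2}2$ hyperplanes $\ell_i=0$ such that the $\ell_i^2$ form a basis of the quadratic forms. Put
\[
 U_P=\PP^n\setminus(\cA\cup\{P=0\}),\qquad E_\cA(P)=(-1)^n\chi(U_P).
\]
Call $a=(a_i)$ \emph{admissible} if $\sum a_i=e$ and the complex numbers $a_i$ are linearly independent over $\mathbb Q$. Put $\alpha_a=\sum a_i\,d\ell_i/\ell_i$. The next count is standard \cite{Sil,Huh13}. We need the fact that one vector $a$ works for every $P$.

\begin{lemma}\label{lem:zeros}
For admissible $a$, the form $dP/P-\alpha_a$ has finitely many zeros on $U_P$, of total multiplicity $E_\cA(P)$.
\end{lemma}

\begin{proof}
Take a normal crossings compactification of $U_P$ dominating $\PP^n$. The form equals $\sum(a_i/e)\,d\log(P/\ell_i^e)$. Along a boundary divisor some $P/\ell_i^e$ has nonzero order, so the residue is nonzero. As a section of the logarithmic cotangent bundle, the form thus has no zero on the boundary. Its zero scheme is complete and affine, hence finite. Its length is the top Chern number, which is $(-1)^n\chi(U_P)$.
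\end{proof}

Until the end of this subsection, $W$ is an irreducible variety with a morphism to $V_e\setminus0$, and $x\in W$. Loci where such Euler characteristics drop were studied by Esterov \cite{Est}.

\begin{lemma}\label{lem:drop}
We have $E_\cA(x)\le E_\cA(W)$. If the inequality is strict, then $x$ lies on an irreducible closed $W'\subset W$ of codimension at most $n+1$ with $E_\cA(W')<E_\cA(W)$.
\end{lemma}

\begin{proof}
Fix an admissible $a$. The zeros in Lemma~\ref{lem:zeros} form a locally closed subscheme $K^\circ\subset W\times\PP^n$. It is locally defined by $n$ equations and has finite fibres, so it is flat over $W$. Let $K$ be its closure. By conservation of number, $E_\cA(y)\le E_\cA(W)$ for every $y$, and the inequality is strict exactly on the image of $K\setminus K^\circ$. Now $K\setminus K^\circ$ is cut out by $P\prod\ell_i$, so it has pure dimension $\dim W-1$. Its fibres over $W$ have dimension at most $n$. Take for $W'$ the image of a component that meets the fibre over $x$.
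\end{proof}

\begin{lemma}\label{lem:vertical}
If $E_\cA(P_t)$ is constant along an arc, then the cycle $\mathcal B$ in \eqref{eq:limit} lies over $\cA$.
\end{lemma}

\begin{proof}
Work over an affine chart $\mathbb A^n$ with coordinates $p$, where $P_t$ becomes $f_t$. Use coordinates $(\lambda:\xi_1:\dots:\xi_n)$ on $\check\PP^n$ in which the gradient is $(f_t:\partial_1f_t:\dots:\partial_nf_t)$. The incidence variety is $I=\{\lambda=0\}=\PP(T^*\mathbb A^n)$. Its complement is $T^*\mathbb A^n$, and there $\cG(P_t)$ is the graph of $df_t/f_t$ over $\{f_t\ne0\}$. This graph is closed, because $df_t/f_t$ is unbounded along any curve approaching $\{f_t=0\}$.

Let $B$ be a component of $\mathcal B$. We claim that $B\not\subset I$. Normalize the total space of the family of graphs, and work near a general point of a divisor $\{u=0\}$ over $B$. We may assume that $t=u^k$, that $f_t=u^jv$ with $v$ a unit, and that $\lambda,\xi_i$ are holomorphic without common zero. On the fibres $u=\text{const}$ we have
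\[
 \textstyle\sum_i\xi_i\,dp_i=\lambda\,dv/v.
\]
If $\lambda$ vanished on $B$, then $B$ would be an integral variety of the contact structure on $I$. It would have dimension at most $n-1$, whereas $\dim B=n$.

Suppose that $B$ does not lie over $\cA$. Choose a general point $(p,\xi)\in B$, so that $(p,\xi)\notin I$ and $p\notin\cA$. Write $\ell_i/\ell_i(p)=1+m_i$, with $m_i$ linear in coordinates centred at $p$. At $p$ the form $\alpha_a$ has value $\sum a_im_i$ and derivative $-\sum a_im_i^2$. The polynomial $\sum a_i(1+m_i)^2$ can be any quadratic polynomial with constant term $e$. So we can make the graph of $\alpha_a$ pass through $(p,\xi)$ with a general Lagrangian tangent space. It is then transverse to $B$. After a small perturbation, $a$ is admissible and the graph still meets the limit cycle in an isolated point of $B$.

This intersection point deforms to a zero of $dP_t/P_t-\alpha_a$ that tends to $\{P_0=0\}$. Hence $E_\cA(P_t)>E_\cA(P_0)$, a contradiction.
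\end{proof}

\begin{proposition}\label{prop:codim}
There is an integer $\kappa\ge1$, depending only on $n$, such that $x$ lies on an irreducible closed $W'\subset W$ with
\[
 \nu(W')=\nu(x),\qquad \dim W-\dim W'\le\kappa\bigl(\nu(x)-\nu(W)\bigr).
\]
\end{proposition}

\begin{proof}
If $\cA$ is general with respect to $P$, then \eqref{eq:euler} and inclusion--exclusion express $E_\cA(P)$ as a linear combination of the $\delta_i(P)$, with coefficients depending only on $n$. Choose arrangements $\cA_0,\dots,\cA_n$ with empty intersection, general with respect to both $x$ and the general point of $W$. Since $\delta_i(W)\ge\delta_i(x)$ for all $i$, Lemma~\ref{lem:mult} gives
\[
 \sum_j\bigl(E_{\cA_j}(W)-E_{\cA_j}(x)\bigr)\le c(n)\bigl(\nu(x)-\nu(W)\bigr).
\]
Each use of Lemma~\ref{lem:drop} lowers the left side by at least one and costs codimension at most $n+1$. We reach $W'\ni x$, of the required codimension, with $E_{\cA_j}(W')=E_{\cA_j}(x)$ for all $j$. Take an arc in $W'$ joining $x$ to general points. By Lemma~\ref{lem:vertical}, $\mathcal B$ lies over $\bigcap\cA_j=\emptyset$. So $\mathcal B=0$ and $\nu(W')=\nu(x)$.
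\end{proof}

\subsection{The number of strata}

\begin{theorem}\label{thm:strata}
Let $X\subset\mathbb A^N\times V_{e_1}\times\dots\times V_{e_r}$ be closed, of dimension at most $m\ge1$, and put $D=(n+1)\sum_j(e_j-1)^n$. The open subset of $X$ on which all $r$ forms are nonzero is a union of at most
\[
 (D+1)\,(3+3\kappa D/m)^m\deg X
\]
irreducible locally closed sets, on each of which all polar degrees of all $r$ forms are constant.
\end{theorem}

\begin{proof}
We may assume that $X$ is irreducible, and we work where the forms are nonzero. Let $\Phi$ be the product of the $r$ discriminants. It has degree $D$, and its multiplicity $\nu$ is the sum of the $r$ multiplicities. Applying Proposition~\ref{prop:codim} to each form in turn shows that the proposition holds for this $\nu$.

Our sets are the irreducible components of $X\cap\{\nu=\sigma\}$ for $0\le\sigma\le D$. The polar degrees are constant on each of them, by Lemma~\ref{lem:mult} and semicontinuity. Fix $\sigma$ and $c$, and consider the closures $Z$ of those components that have codimension $c$ in $X$. If $Z\subset W\subset X$ with $W$ irreducible, the proposition at a general point of $Z$ gives
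\begin{equation}\label{eq:stable}
 \nu(W)\le\sigma-\lceil(\dim W-\dim Z)/\kappa\rceil.
\end{equation}

We construct effective cycles $X_c=X,X_{c-1},\dots,X_0$, with $\dim X_k=\dim Z+k$, such that each component of $X_k$ contains some $Z$. Given $X_k$, let $f_k$ be a general linear combination of the derivatives of $\Phi$ of order at most $\sigma-\lceil k/\kappa\rceil$. By \eqref{eq:stable}, $f_k$ vanishes on no component of $X_k$. Let $X_{k-1}$ be the divisor of $f_k$ on $X_k$, with the components containing no $Z$ discarded. Then $\deg X_0\le D^c\deg X$.

The polynomial $f_k$ vanishes to order at least $k/\kappa$ along each $Z$. So the multiplicity of $X_{k-1}$ along $Z$ is at least $k/\kappa$ times that of $X_k$ \cite[Corollary~12.4]{Ful}. Each $Z$ therefore occurs in $X_0$ with coefficient at least $c!/\kappa^c$, and there are at most $(\kappa D)^c\deg X/c!$ of them. Finally,
\[
 \sum_{c\le m}\frac{(\kappa D)^c}{c!}\le(1+\kappa D/m)^m\sum_c\frac{m^c}{c!}\le(3+3\kappa D/m)^m.\qedhere
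\]
\end{proof}

\subsection{Curves on a varying surface}

\begin{lemma}\label{lem:persist}
Let $F_t,G_t$ be arcs of forms on $\PP^3$, with $F_0,G_0$ coprime, and put $Y_t=\{F_t=G_t=0\}$. Suppose that $F_t^2$, $G_t$ and $F_tG_t$ have constant polar degrees. Then each irreducible component of $Y_0$ is the limit, as a cycle, of a unique irreducible component of $Y_t$.
\end{lemma}

\begin{proof}
Give $Y_t$ its reduced structure. By \eqref{eq:euler} and inclusion--exclusion, $\deg Y_t$ and $\chi(Y_t)$ are constant. The complete intersections form a flat family, so $Y_t\to Y_0$ as cycles. In particular, $Y_t$ has exactly one sheet near each smooth point of $Y_0$.

Let $B_p$ be a small ball around a singular point $p$ of $Y_0$. We claim that $Y_t\cap B_p$ is connected for small $t$. Otherwise, after a base change, the total space near $p$ is a union of two surfaces that are disjoint for $t\ne0$. They share no branch of $Y_0$, so they meet only at $p$. The total space is a complete intersection, so this contradicts Hartshorne's connectedness theorem \cite{Har62}.

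It follows that $\chi(Y_t)-\chi(Y_0)=-\sum_pb_1(Y_t\cap B_p)$. Hence each $Y_t\cap B_p$ is acyclic, and $b_2(Y_t)=b_2(Y_0)$. So the two curves have equally many irreducible components. The limits of the components of $Y_t$ partition the components of $Y_0$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:gcd}
Let $F_t,G_t,U_t$ be arcs of forms on $\PP^3$, with $F_0$ irreducible and prime to $G_0U_0$. Suppose that $F_tG_tU_t$ has constant polar degrees. Then the divisor $\min(\dv G_t,\dv U_t)$ on the normalization of $\{F_t=0\}$ has constant degree.
\end{lemma}

\begin{proof}
Restrict to a general plane. By \eqref{eq:euler}, the reduced plane curves $F_tG_tU_t=0$ have constant degree and Euler characteristic, hence constant total Milnor number. Their singular points therefore do not split \cite{Le}, and each has constant topological type \cite{LR}. Thus the branches and their intersection numbers are constant. So are the multiplicities of the branches in $G_t$ and $U_t$, since these forms vary continuously. The degree in question is the sum, over the branches of $F_t=0$, of the smaller of the orders of $G_t$ and $U_t$.
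\end{proof}

\section{Curves of small genus}\label{sec:small}

Let $d\ge2$, and let $Z$ be a component of $\mathcal C_d$ whose general member is integral. Choose an integral curve $C\in Z$ lying on no other component. Let $S=\{F=0\}$ be a surface of least degree $s$ containing $C$. Then $F$ is irreducible and $C\not\subset\operatorname{Sing}S$. Choose coordinates so that none of the finitely many chosen curves lies in $\{x_0=0\}$.

From $\binom{s+2}3\le h^0(\OO_C(s-1))\le sd$ we get $s^2<6d$. In this section and the next we fix $s$ and put
\[
 \rho=\lceil6d/s^2\rceil\ge2,\qquad l=3\rho s,\qquad\gamma=5s^3\rho^{4/3}.
\]
Thus $6d\le\rho s^2\le12d$. All implied constants are absolute. Since $h^0(\OO_S(2\rho s))\ge\rho^2s^3/2>2\rho sd+1$, there is a form $G_0$ of degree $2\rho s$ that vanishes on $C$ but not on $S$.

Let $\bar S$ be the normalization of $S$, with hyperplane class $H$. We regard $C$ as a Weil divisor on $\bar S$ and put $h=h^0(\bar S,C)$. A general plane section $B\subset\bar S$ is a smooth connected curve in the smooth locus. Restriction to $B$ gives, for every Weil divisor $W$,
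\begin{equation}\label{eq:restrict}
 h^0(W)-h^0(W-H)\le\max(H\cdot W+1,0).
\end{equation}
Consequently,
\begin{equation}\label{eq:h}
 h\le(d/s+1)(d+1)\le\rho^2s^3,\qquad |h^0(C+jH)-h|\le\gamma\quad(|j|\le2s).
\end{equation}
Recall that $K_{\bar S}\sim(s-4)H-\mathfrak C$, where $\mathfrak C\ge0$ is the conductor divisor. The partial derivatives of $F$ lie in the conductor ideal.

\begin{lemma}\label{lem:genus}
Let $\Gamma\in|C|$ be a prime divisor with multiplicity at least $k$ at $n\ge0$ smooth points of $\bar S$. Then its geometric genus is at most $h+\gamma-n\binom k2$.
\end{lemma}

\begin{proof}
Take a resolution of $\bar S$ that is an isomorphism over the smooth locus, and let $\Gamma'$ be the strict transform. By Kawamata--Viehweg vanishing, $H^0(K+\Gamma'+H)$ surjects onto $H^0(\omega_{\Gamma'}(H))$. Hence $p_a(\Gamma')\le h^0(\bar S,C+(s-3)H)\le h+\gamma$. Each of the $n$ points lowers the genus by at least $\binom k2$.
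\end{proof}

A form of degree $l$ has too many coefficients for our purpose. The next lemma replaces the ideal of a curve by a shorter description. It combines a comparison of Hilbert functions, in the manner of \cite{CP}, with the classical B\'ezoutian. Write $x=(x_1,x_2,x_3)$ for the coordinates on $\{x_0=1\}$, let $w=(w_1,\dots,w_{12})$ and $z$ be new variables, and put $y=(x,w)$.

\begin{lemma}\label{lem:compress}
Let $\Gamma\not\subset\{x_0=0\}$ be an integral space curve of degree $d$ and geometric genus $g\le11\gamma$, lying on no surface of degree less than $s$. There are $E_1,\dots,E_{15},\Theta\in\CC[x,w,z]$, of degree $O(s)$ in $x$ and $O(\rho^{1/9})$ in $(w,z)$, with the following property. A polynomial $G(x)$ of degree at most $l$ vanishes on $\Gamma$ if and only if
\[
 \Theta G=\textstyle\sum_iA_iE_i
\]
for some $A_i$ of degree $O(l)$ in $x$ and $O(\rho)$ in $(w,z)$.
\end{lemma}

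\begin{proof}
Replace $\Gamma$ by its normalization, and let $\Delta$ be the divisor of $x_0$. Let $q\ge2s$ be the least integer with $e:=qd\ge4g$. Then $e=O(s^3\rho^{4/3})$. Let $z\in L(q\Delta)$ be a general function. Its polar divisor is $q\Delta$, it has $e$ distinct zeros, and any $\lfloor e/2\rfloor$ of them are general points of $\Gamma$.

The polynomials in $x$ of degree less than $s$ inject into $\CC(\Gamma)$, and they form a space of dimension at least $s^3/6$. So the zeros of $z$ can be split into $O(\rho^{4/3})$ groups, each imposing independent conditions on these polynomials. Label the groups by distinct points of $\{0,\dots,b\}^{12}$, with $1\le b=O(\rho^{1/9})$. Since $H^1(q\Delta)=0$, there are $w_1,\dots,w_{12}\in L(2q\Delta)$ whose values on each group form its label. Polynomials of degree less than $s$ in $x$ and at most $b$ in each $w_j$ then take arbitrary values on the fibre $z=0$.

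Let $\mathcal P'$ be the space of polynomials of degree at most $2s$ in $x$ and at most $2b+1$ in each $w_j$. Squaring the Lagrange interpolants and multiplying by affine functions shows that $\mathcal P'$ realizes arbitrary $1$-jets in $y$ at the points of this fibre. The same then holds for a general fibre of $z$.

Put $c=48b+25$ and $\mathcal P=\bigoplus_{j\le c}z^j\mathcal P'$. The restriction of $\mathcal P$ to $\Gamma$ lies in $L(2cq\Delta)$, so it has dimension less than $2(c+1)e$. We claim that the elements of $\mathcal P$ vanishing on $\Gamma$ have $y$-differentials of rank $15$ at a general point. If not, choose at each point of $c+1$ general fibres a nonzero vector killed by all these differentials. Values, together with derivatives along these vectors, give a surjection $\mathcal P\to\CC^{2(c+1)e}$ that factors through restriction to $\Gamma$. This is impossible. So there are $E_1,\dots,E_{15}\in\mathcal P$ vanishing on $\Gamma$ with $\det(\partial E/\partial y)\ne0$ on $\Gamma$.

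Let $\eta\in\CC(\Gamma)^{15}$ be the restriction of $y$. By divided differences, $E_i(y,z)=\sum_ja_{ij}(y_j-\eta_j)$. Put $\theta=\det(a_{ij})\in\CC(\Gamma)[y]$. Cramer's rule writes each $\theta\cdot(y_j-\eta_j)$ as a combination of the $E_i$. If $G(\eta)=0$, divided differences for $G$ then give $\theta G=\sum A_i'E_i$.

Apply the trace $\CC(\Gamma)\to\CC(z)$ to all coefficients, and put $\Theta=\operatorname{Tr}\theta$ and $A_i=\operatorname{Tr}A_i'$. The trace of a function in $L(jq\Delta)$ is a polynomial in $z$ of degree at most $j$. This gives the degree bounds.

For the converse, it is enough to show that $\Theta\ne0$ on $\Gamma$. On a general fibre, $\Theta$ is the sum of the specializations $\theta_p$ at the points $p$ of the fibre. By Cramer's rule, $\theta_p$ vanishes at the other points of the fibre, while $\theta_p(p)=\det(\partial E/\partial y)(p)\ne0$.
\end{proof}

A \emph{constant family} will mean an irreducible family of triples $(F,G,U)$ of nonzero forms of degrees $s,l-s,l$, on which $F^2$, $G$, $FG$ and $FGU$ have constant polar degrees.

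\begin{proposition}\label{prop:cover}
For each $Z$ in a finite set, suppose we are given:
\begin{enumerate}
\item a nonzero form $F_Z$ of degree $s$;
\item curves $\Gamma_{Z,1},\dots,\Gamma_{Z,38}$ as in Lemma~\ref{lem:compress};
\item a nonempty Zariski open set $\Omega_Z$ of pairs of nonzero forms, in the vector space of all $(G,U)$ of degrees $l-s,l$ such that $U-jx_0^sG$ vanishes on $\Gamma_{Z,j}$ for $1\le j\le38$.
\end{enumerate}
Then we can choose $(G_Z,U_Z)\in\Omega_Z$ so that the triples $(F_Z,G_Z,U_Z)$ are covered by $\exp(O(d^{3/2}))$ constant families.
\end{proposition}

\begin{proof}
Let $p_Z\in\mathbb A^m$ list the coefficients of $F_Z$ and of the $38$ tuples $(E_i,\Theta)$. We may take $m\asymp s^3\rho^{13/9}$. By Lemma~\ref{lem:compress}, the vanishing conditions are equations bilinear in $p_Z$ and in a vector $v\in\mathbb A^{m'}$. Here $v$ lists $G$, $U$ and the $A_i$, so $m'\le s^3\rho^{O(1)}$.

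Fix a general affine subspace $L_j\subset\mathbb A^{m'}$ of each codimension $j$. If the solution space for $p_Z$ has dimension $j$, it meets $L_j$ in a single point $v_Z$, and this point gives a pair in $\Omega_Z$.

The set of all solutions $(p,v)$ with $v\in L_j$ is open in a linear section of the Segre variety $\PP^m\times\PP^{m'}$. By B\'ezout's inequality its degree is at most $\binom{m+m'}m$. The same bound holds in $\mathbb A^{m+m'}$, which is a linear projection. A component through $(p_Z,v_Z)$ has dimension at most $m$, since its fibre over $p_Z$ is a point.

Take the union of these components over all $Z$, and adjoin $F^2$, $FG$ and $FGU$ as further coordinates. The resulting variety has dimension at most $m$ and degree at most $3^m(m'+1)\binom{m+m'}m=\rho^{O(m)}$. Theorem~\ref{thm:strata}, with $D=O(\rho^3s^3)$, gives $\rho^{O(m)}$ constant families. Finally,
\[
 m\log\rho=O(s^3\rho^{13/9}\log\rho)=O(s^3\rho^{3/2})=O(d^{3/2}).\qedhere
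\]
\end{proof}

\begin{corollary}\label{cor:small}
At most $\exp(O(d^{3/2}))$ components $Z$ have $h\le10\gamma$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:genus}, $C$ has geometric genus at most $11\gamma$. Apply Proposition~\ref{prop:cover} with $\Gamma_{Z,j}=C$ for all $j$ and with the open conditions $F\nmid G$ and $U\ne0$. Multiples of $G_0$ show that these conditions can be met.

For a general member of one of the constant families, $\{F=G=0\}$ has at most $sl\le36d$ components. They sweep out at most $36d$ irreducible families of cycles. By Lemma~\ref{lem:persist}, $C$ lies in the closure of one of these. That family determines $Z$, because $C$ lies on no other component.
\end{proof}

\section{Curves of large genus}\label{sec:large}

Assume now that $h>10\gamma$. Then $d>s^2$ by \eqref{eq:h}. Put $k=\lceil h/\gamma\rceil$. Then $k>10$, $k^2\le\gamma$ and $k(d+1)\le h/2$.

Let $\widetilde S\to\bar S$ be a resolution on which the moving part $M$ of $|C-2sH|$ has no base points. We have $H\cdot M\le d$ and $h^0(M)\ge h-\gamma$. Restricting to $B$ as in \eqref{eq:restrict}, we see that $M-kH$ is effective. In particular $M$ is big, and its general member is smooth and connected. On that member, Riemann--Roch and Clifford's theorem give
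\[
 h^0(M)\le2+\tfrac12M^2+\tfrac12\max(-K_{\widetilde S}\cdot M,0).
\]
The divisor $K_{\widetilde S}+3H$ is effective, because its sections surject onto those of $K_B+2H$. So $-K_{\widetilde S}\cdot M\le3d$, and
\begin{equation}\label{eq:M}
 \tfrac12M^2\ge h-2\gamma.
\end{equation}

Put $n=\lfloor M^2/k^2\rfloor-2\ge2$. Let $N\ge0$ be the sum, on $\bar S$, of the fixed part of $|C-2sH|$, the conductor $\mathfrak C$, and a plane section. Choose very general points $p_1,\dots,p_n$. They are smooth points of $S$ and do not lie on $N$.

\begin{lemma}\label{lem:A}
There is a reduced divisor $A$ on $\bar S$ with $A+N\sim C-sH$ and with multiplicity at least $k-1$ at each $p_i$. It can be chosen to have no component in any given finite set of curves.
\end{lemma}

\begin{proof}
Blow up the $p_i$ on $\widetilde S$, with exceptional curves $\mathcal E_i$. We show that $M'=M-k\sum\mathcal E_i$ is nef, by the method of \cite{EL,Xu,Kuc}. Let $\Gamma\subset\widetilde S$ be an integral curve with multiplicities $m_i$ at the $p_i$, and put $\mu=\sum m_i$. We need $M\cdot\Gamma\ge k\mu$. This is clear if $\mu=0$. If $\mu=1$, then $\Gamma$ passes through a general point, so $M\cdot\Gamma\ge kH\cdot\Gamma\ge k$.

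Let $\mu\ge2$. Moving one of the points deforms $\Gamma$, and this gives the Ein--Lazarsfeld--Xu inequality: $\Gamma^2\ge\sum m_i^2-m_j$ whenever $m_j>0$. Hence
\[
 \Gamma^2\ge\frac{\mu(\mu-1)}{\min(n,\mu)}\ge\frac{\mu^2}{n+2}.
\]
The Hodge index theorem now gives $(M\cdot\Gamma)^2\ge M^2\mu^2/(n+2)\ge k^2\mu^2$.

On the blow-up consider
\[
 K+M'+3H=K_{\widetilde S}+M+3H-(k-1)\textstyle\sum\mathcal E_i.
\]
By Kawamata--Viehweg vanishing, its sections cut out the complete system $|K_B+M+2H|$ on $B$. That system has no base points. Let $A$ be the image in $\bar S$ of a general member. It meets $B$ in distinct points avoiding any given finite set, and every curve on $\bar S$ meets $B$. So $A$ is reduced and avoids the given curves. Its class is $C-sH-N$ by the formula for $K_{\bar S}$.
\end{proof}

Let $\sigma_C$ be the section defining $C$, and let $F'$ be a nonzero partial derivative of $F$. Put
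\[
 \tau_0=F'x_0^{\rho s-s+1}G_0/\sigma_C\in H^0(\bar S,lH-C).
\]
Fix $A$ with no component over $\operatorname{Sing}S$ or in $\dv\tau_0$. We also write $A$ for its image in $S$. Let $\sigma_0\in H^0(C-sH)$ have divisor $A+N$.

Let $A'\to A$ be the normalization at all points except the $p_i$. In the residue sequence
\[
 0\to\OO_S(s)\to\Hom(I_A,\OO_S(s))\to\omega_A(4)\to0,
\]
let $\Psi$ be the space of global sections of the middle term whose residue lies in $H^0(\omega_{A'}(4))$. Since $H^1(\OO_S(s))=0$, every such residue occurs. Elements of $\Psi$ have at most simple poles along $A$. So $\Psi\sigma_0$ is a subspace of $H^0(\bar S,C)$, and its elements vanish on $N$.

Let $\Lambda\subset H^0(\bar S,C)$ be the space of sections with multiplicity at least $k-2$ at every $p_i$.

\begin{lemma}\label{lem:Lambda}
We have $H^0(\bar S,C)=\Lambda+\Psi\sigma_0$. The system $\Lambda$ has no fixed curve, and the image in $\PP^3$ of its general member satisfies the hypotheses of Lemma~\ref{lem:compress}.
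\end{lemma}

\begin{proof}
Let $\widetilde A$ be the normalization of $A$. Since $H^1(\omega_{\widetilde A}(4))=0$, the space $\Psi$ surjects onto $\omega_{A'}/\omega_{\widetilde A}$. At $p_i$ this sheaf is the quotient of $\OO_{S,p_i}$ by the adjoint ideal of $A$, which lies in $\mathfrak m_{p_i}^{k-2}$. So $\Psi\sigma_0$ surjects onto $\bigoplus_i\OO(C)/\mathfrak m_{p_i}^{k-2}$. This is the first assertion.

For every choice of $A$, the space $\Lambda$ contains $\sigma_0H^0(\OO_S(s))$. So $\Lambda$ defines a birational map, and its fixed curves lie in $N$. By the first assertion, such a curve would be fixed in $|C|$. But $C$ is prime and $h\ge2$, so there is none. By Bertini's theorem the general member is prime, and its image is an integral curve of degree $d$. As $d>s^2$, it lies on no surface of degree less than $s$.

Finally, \eqref{eq:M} gives
\[
 n\binom{k-2}2\ge\Bigl(\frac{M^2}2-\frac{3k^2}2\Bigr)\Bigl(1-\frac5k\Bigr)\ge h-9\gamma.
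\]
By Lemma~\ref{lem:genus}, the geometric genus is at most $10\gamma$.
\end{proof}

Thus $C$ differs from a curve of small genus by an element of $\Psi\sigma_0$. Elements of $\Psi$ survive every deformation.

\begin{lemma}\label{lem:extend}
Let $\mathcal S=(S_t)$ be an arc of surfaces of degree $s$ with $S_0=S$. Let $\mathcal Y\subset\mathcal S$ be a reduced surface whose fibres $A_t$ tend to $A$ as cycles. Then every $\psi\in\Psi$ extends to a section of $\Hom(I_{\mathcal Y},\OO_{\mathcal S}(s))$.
\end{lemma}

\begin{proof}
Let $\mathcal Y'\to\mathcal Y$ be the $S_2$-ification. It is finite, and it is an isomorphism outside a finite set. It is also an isomorphism over each $p_i$, where $\mathcal Y$ is a divisor in a smooth threefold. The special fibre $A''$ of $\mathcal Y'$ is Cohen--Macaulay and generically reduced, hence reduced. So $A'\to A$ factors through $A''$, and $\omega_{A'}\subset\omega_{A''}$.

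The dualizing sheaf of $\mathcal Y'$ is flat over the arc, with fibre $\omega_{A''}$, and $H^1(\omega_{A''}(4))=0$. So the residue of $\psi$ extends to a section of $\omega_{\mathcal Y'}(4)=\mathcal Ext^1(\OO_{\mathcal Y},\OO_{\mathcal S}(s))$. Since $H^1(\OO_{\mathcal S}(s))=0$, this section lifts to $\Hom(I_{\mathcal Y},\OO_{\mathcal S}(s))$. On $S$ the lift differs from $\psi$ by a form of degree $s$, which we subtract.
\end{proof}

\begin{proposition}\label{prop:large}
At most $\exp(O(d^{3/2}))$ components $Z$ have $h>10\gamma$.
\end{proposition}

\begin{proof}
The members of $|C|$ map to cycles in $Z$, and a nonempty open set of them lie on no other component. Choose $\sigma_1\in\Lambda$ general. By Lemma~\ref{lem:Lambda} there is $\psi\in\Psi$ such that the cycle $C^*$ defined by $\sigma_1+\psi\sigma_0$ lies on $Z$ alone. The sections $\sigma_0,\sigma_1$ vanish on no common curve.

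Let $\Gamma_{Z,j}$ be the curve defined by $\sigma_1-jx_0^s\sigma_0$, for $1\le j\le38$. These are distinct general members of $\Lambda$. Suppose that $U-jx_0^sG$ vanishes on $\Gamma_{Z,j}$ for every $j$. Then $\sigma_0U-\sigma_1G$ vanishes on all $38$ curves. It is a section of $C+(l-s)H$, which has degree at most $37d$, so it is zero. Hence on $\bar S$
\[
 (G,U)=(\tau\sigma_0,\tau\sigma_1),\qquad\tau\in H^0(lH-C).
\]
Let $\Omega_Z$ be the set of pairs for which $\tau$ vanishes on no component of $A$. It is nonempty: $\tau_0\sigma_0$ and $\tau_0\sigma_1$ are restrictions of forms, because $F'$ lies in the conductor. Apply Proposition~\ref{prop:cover}. It remains to show that a constant family $\Sigma$ containing the chosen triple determines $Z$.

For a general member $(F_t,G_t,U_t)$ of $\Sigma$, put $R_t=\min(\dv G_t,\dv U_t)$ on the normalization $\bar S_t$. The complete linear systems $|\dv U_t-R_t|$ form a projective bundle over a dense open subset of $\Sigma$. They define an irreducible family $\mathcal F_\Sigma$ of cycles in $\PP^3$. We show that $C^*$ lies in its closure. It then follows that $Z$ is the only component containing $\mathcal F_\Sigma$.

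Take an arc in $\Sigma$ joining the chosen triple to general members, and regard all divisors as cycles in $\PP^3$. For every $\lambda\in\CC$, the limit of $R_t$ is at most $\dv(U+\lambda x_0^sG)$. So it is at most $\dv\tau$. By Lemma~\ref{lem:gcd} the degrees agree, and $R_t\to\dv\tau$.

By Lemma~\ref{lem:persist}, $A$ is the limit of a union $A_t$ of components of $\{F_t=G_t=0\}$. Extend $\psi$ to $\psi_t$ by Lemma~\ref{lem:extend}. Then $V_t=\psi_tG_t$ is the restriction of a form of degree $l$, regular in $t$, and $\dv V_t\ge\dv G_t-A_t$. The form $U$ vanishes on no component of $A$, so $U_t$ vanishes on no component of $A_t$. Therefore $\dv V_t\ge R_t$, and $\dv(U_t+V_t)-R_t$ belongs to $\mathcal F_\Sigma$. Its limit is
\[
 \dv(\tau\sigma_1+\psi\tau\sigma_0)-\dv\tau=C^*.\qedhere
\]
\end{proof}

\section{Curves with prescribed incidence graphs}\label{sec:lower}

The notation of this section is independent of the previous two. Let $n^2\le r\le2n^2$ and $a=2n+4$. Fix a bipartite graph $\Gamma\subset\{1,\dots,r\}\times\{1,\dots,n\}$.

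Choose general lines $L_1,\dots,L_r$ and general planes $\Pi_1,\dots,\Pi_n$. The set $B_j$ of the $r$ points $L_i\cap\Pi_j$ imposes independent conditions on plane curves of degree $2n$. So the ideal of any subset of $B_j$ is generated in degree $2n+1$. Put
\[
 A_j=\{L_i\cap\Pi_j:(i,j)\in\Gamma\},
\]
and let $D_j\subset\Pi_j$ be a general curve of degree $a$ through $A_j$. The $D_j$ are smooth and pairwise disjoint. Each avoids $B_j\setminus A_j$ and the triple points of the planes, and is transverse to the other planes. The nodal curve
\[
 W=L_1\cup\dots\cup L_r\cup D_1\cup\dots\cup D_n
\]
has degree $r+na$ and incidence graph $\Gamma$.

\begin{lemma}\label{lem:reg}
We have $H^1(I_W(l))=H^2(I_W(l))=0$ for $l\ge8n+6$.
\end{lemma}

\begin{proof}
Let $W_j$ be the union of the lines and $D_1,\dots,D_j$. We prove the vanishing for $W_j$ when $l\ge7n+6+j$. By Hartshorne--Hirschowitz \cite{HH82}, general lines impose independent conditions on forms of degree $l$ when $\binom{l+3}3\ge r(l+1)$. This holds for $l\ge4n$, which settles $j=0$.

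For $j\ge1$ there is an exact sequence
\[
 0\to I_{W_{j-1}}(l-1)\to I_{W_j}(l)\to I_{T/\Pi_j}(l-a)\to0,
\]
where $T$ consists of $B_j\setminus A_j$ and the sets $D_i\cap\Pi_j$ for $i<j$. Each of the latter is a set of $a$ collinear points.

Every point of $T$ is separated from the others by a curve of degree at most $5n+2$. For a point of $B_j$, use the lines $\Pi_i\cap\Pi_j$ and a curve of degree $2n$. For a point of $D_i\cap\Pi_j$, use the other $j-2$ of these lines, $a-1$ further lines, and a curve of degree $2n+1$ through $B_j$. So the last sheaf has no higher cohomology for $l\ge7n+6$.
\end{proof}

\begin{lemma}\label{lem:rigid}
The curve $W$ lies on a unique component of the Hilbert scheme. The general member of that component is a union of lines and plane curves of degree $a$ with incidence graph $\Gamma$.
\end{lemma}

\begin{proof}
The curves just constructed form a family of dimension
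\[
 \delta=4r+n\Bigl(\binom{a+2}2+2\Bigr)-|\Gamma|.
\]
It suffices to show that $h^0(N_W)\le\delta$.

A section of $N_W$ restricts on each component to a normal field. At a node this field has at most a simple pole, in the direction of the other branch, and the pole is present exactly when the section smooths the node \cite{HH85}. The lines are transverse to $\Pi_j$, so a pole on $D_j$ survives in the quotient $N_{\Pi_j}|_{D_j}=\OO_{D_j}(1)$. But $A_j$ imposes independent conditions on $\omega_{D_j}(-1)=\OO_{D_j}(2n)$. By Riemann--Roch,
\[
 h^0(\OO_{D_j}(1)(A_j))=h^0(\OO_{D_j}(1)).
\]
So no section smooths a node.

A section is therefore a collection of regular normal fields on the components. At each node $p\in L_i\cap D_j$, the two fields agree modulo $T_pL_i+T_pD_j$. These $|\Gamma|$ conditions are independent, because sections of $N_{D_j/\Pi_j}=\OO_{D_j}(a)$ take arbitrary values on $A_j$. Since $h^0(N_{L_i})=4$ and $h^0(N_{D_j})=\binom{a+2}2+2$, we get $h^0(N_W)\le\delta$.
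\end{proof}

We pass to smooth curves by liaison \cite{PS}. The comparison of Hilbert schemes under liaison is due to Kleppe \cite{Kle}; we need only an easy case.

\begin{proposition}\label{prop:lower}
If $k\ge8n+10$ and $d=k^2-r-na$, then $N_d\ge2^{rn}/(r!\,n!)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:reg}, $I_W(k)$ is globally generated. Since $W$ is nodal, a general surface $S\supset W$ of degree $k$ is smooth. The system $|kH-W|$ on $S$ has no base points. Let $C$ be a general member, a smooth curve of degree $d$. Liaison gives
\[
 h^1(I_C(j))=h^1(I_W(2k-4-j))=0\quad(j\le k),\qquad
 h^0(I_C(k))=2+h^1(\OO_W(k-4))=2.
\]
In particular $C$ is connected.

By cohomology and base change, every curve $C_u$ near $C$ lies on exactly a pencil of surfaces of degree $k$, and these pencils vary algebraically. Let $W_u$ be the residual of $C_u$ in the base curve of its pencil. Locally the $W_u$ form a relative Cartier divisor on a smooth family of surfaces, so they are a flat deformation of $W$. By Lemma~\ref{lem:rigid}, the $W_u$ near $W$ lie on a single component of the Hilbert scheme, and this component determines $\Gamma$ up to relabelling.

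The curve $W_u$ depends only on $C_u$ and $k$. So a component through $C$ determines $\Gamma$ up to permutations of the lines and of the planes. There are $2^{rn}$ graphs and $r!\,n!$ such permutations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $d$, put $n=\lfloor\sqrt d/9\rfloor$. Let $k$ be the least positive integer with $k^2\ge d+na+n^2$, and put $r=k^2-d-na$. Then $n^2\le r\le n^2+2k\le2n^2$ and $k\ge9n\ge8n+10$. Proposition~\ref{prop:lower} gives
\[
 \log N_d\ge(\log2-o(1))\,n^3=\Bigl(\frac{\log2}{729}-o(1)\Bigr)d^{3/2}.
\]

For the upper bound, sum Corollary~\ref{cor:small} and Proposition~\ref{prop:large} over $s<\sqrt{6d}$. There is thus an absolute constant $c$ such that, for every $d\ge1$, at most $\exp(cd^{3/2})$ components of $\mathcal C_d$ have integral general member. Integrality is an open condition, and every cycle is a sum of integral curves. So $\mathcal C_d$ is covered by sums of such components, and
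\[
 \overline N_d\le\sum_{d_1+\dots+d_j=d}\exp\Bigl(c\sum_id_i^{3/2}\Bigr)\le2^d\exp(cd^{3/2}).\qedhere
\]
\end{proof}

\begin{corollary}
The largest number of irreducible components of $\mathcal H_{d,g}$, as $g$ varies, is $\exp(\Theta(d^{3/2}))$.
\end{corollary}

\begin{proof}
At most $d^2$ genera occur in degree $d$.
\end{proof}

\begin{remark}
The constants in Theorem~\ref{thm:main} are far apart. The proof does not show that $d^{-3/2}\log N_d$ has a limit.
\end{remark}

\end{document}
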